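\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\co}{\mathcal O}
\newcommand{\fp}{\mathfrak p}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\begin{document}
\title{The largest prime factor of a polynomial\\ in short intervals and progressions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
Let $f$ be an irreducible polynomial of degree at least $2$. We show that, along any arithmetic progression of $N$ integers of size $N^{O(1)}$, a positive proportion of the values of $f$ have a prime factor larger than $N^{1+\varpi}$. Hu and Lee recently treated the interval $(N,2N]$. We also prove the linear analogue, which is Sylvester's theorem on progressions with a power gain. For the integers in $(X,X+X^\theta]$, and most small $\theta$, we improve Jutila's exponent $\theta+c\theta^3$ to $\theta+c\theta^2$.
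\end{abstract}

\section{Introduction}

Chebyshev's problem asks for a large prime dividing a product of $N$ consecutive values of an irreducible polynomial $f$. Primes of size about $N$ are easily found, and the difficulty is to exceed $N$ by a fixed power. For the first $N$ values Hooley \cite{hooley} achieved this when $f=X^2+1$, and Heath-Brown \cite{hb} when $f=X^3+2$. Irving \cite{irving} raised the exponent in the latter result from $1+10^{-303}$ to $1+10^{-52}$. Ermoshin \cite{ermoshin} dealt with all monic cubics, and various quartics were handled by Dartyge \cite{dartyge}, de la Bret\`eche \cite{breteche}, and Dartyge and Maynard \cite{dm}. Very recently Hu \cite{hu} and Lee \cite{lee} independently obtained a power gain in every degree. (We know Hu's work only through the account in \cite{lee}.)

Much less is known when the $N$ arguments are far larger than $N$. For the integers in $(X,X+X^\theta]$ a power gain follows from estimates for exponential sums, as was shown by Ramachandra \cite{ramachandra} and Jutila \cite{jutila}. For an arithmetic progression with a large common difference one has Sylvester's theorem \cite{sylvester}, which supplies a prime exceeding $N$, and refinements such as those of Shorey and Tijdeman \cite{st}. We will obtain a power gain for polynomials of every degree, with coefficients as large as any fixed power of $N$.

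\begin{thm}\label{mainthm}
Let $K$ be a number field of degree $d\geq 2$, let $A\geq d$ and put $\varpi=2^{-13dA}$. Suppose that $N$ is sufficiently large in terms of $K$ and $A$. Let $g\in\Z[X]$ be any polynomial of degree $d$ which has a root generating $K$ and which satisfies
$$|g(n)|\leq N^A\log N\qquad(1\leq n\leq N).$$
Then $g(n)$ has a prime factor larger than $N^{1+\varpi}$ for at least $\varpi N$ of the integers $n\in[1,N]$.
\end{thm}

For a fixed irreducible $f$ the theorem applies to $g(n)=f(c+bn)$, uniformly for integers $b\neq0$ and $c$ of size $N^{O(1)}$. In particular, for every $\theta\in(0,1]$ there is a $\theta'>\theta$ such that $f(n)$ has a prime factor larger than $X^{\theta'}$ for a positive proportion of the $n\in(X,X+X^\theta]$.

In degree $1$ we must of course assume that the values are themselves larger than $N$ by a power. This turns out to be the only obstruction.

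\begin{thm}\label{linearthm}
There is an absolute constant $c_0>0$ with the following property. Let $0<\varepsilon\leq1$ and $A\geq2$, put $\varpi=c_0\varepsilon A^{-8}$, and suppose that $N$ is sufficiently large in terms of $\varepsilon$ and $A$. If $b,c$ are coprime positive integers with
$$N^{1+\varepsilon}\leq c+bN\leq N^A$$
then at least $\varpi N$ of the numbers $c+b,\ldots,c+Nb$ have a prime factor larger than $N^{1+\varpi}$.
\end{thm}

These exponents are small only because of one case, that in which the values are close in size to an integral power of $N$. Away from it we can do far better.

\begin{thm}\label{genericthm}
Let $f\in\Z[X]$ be irreducible of degree $d\geq1$. Let $0<\theta<1$ and suppose that $d/\theta=r+\phi$ with $r\in\Z$ and $0<\phi<1$. If $X$ is a sufficiently large integer and $N=[X^\theta]$ then, for at least $\phi^2N/6$ of the integers $n\in(X,X+N]$, $f(n)$ has a prime factor larger than
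$$N^{1+\phi(1-\phi)/(3r)}.$$
\end{thm}

When $d=1$ this gives a prime factor of size at least $X^{\theta+\theta^2\phi(1-\phi)/3}$, whereas Jutila \cite{jutila} obtained $X^{\theta+c\theta^3}$ by Vinogradov's method. Our bound is the stronger unless $1/\theta$ is within $O(\theta)$ of an integer, and its proof uses no exponential sums.

We briefly describe the arguments. Suppose that the values have size $N^a$ and have no prime factor above $N^{1+\varpi}$. Each of their prime factors above $N$ is then about $N$, so the $N$-smooth part of each value is about $N^{a-J}$ for some integer $J$. By Chebyshev's identity this part is at most $N$ on geometric average. If $a=r+\phi$ is not an integer then it must often be close to $N^\phi$, and an upper-bound sieve shows that it is not.

If $a$ is nearly an integer we follow Heath-Brown and look for many values with a smooth divisor above $N^{1+\delta}$. This leads to exponential sums over the roots of $g$. For $d\geq2$ we use Lee's parametrisation of the roots. It produces a phase to a large auxiliary modulus, which Lee removes by sorting the divisors into residue classes. In our setting this modulus may be far larger than the divisors, and it is accompanied by a rapidly oscillating real phase. We remove both by raising the sum to a high power and sorting tuples of primes $l_1,\ldots,l_k$ according to the value of $\sum1/l_i$. For $d=1$ nothing is left to oscillate after this step. There we adapt instead the method of Karatsuba \cite{karatsuba}, to whom the use of such sums of reciprocals is due.

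Our results fall well short of what should be true. One expects prime factors almost as large as the values themselves, while ours are only a little larger than the number of terms. We also require the field $K$ to be fixed. We have not tried to optimise the exponents, although for $X^3+2$ on $(N,2N]$ Theorem \ref{mainthm} happens to give $\varpi=2^{-117}$, which is larger than the value in \cite{irving}.

\section{Chebyshev's Approach}\label{chebsec}

Until Section \ref{finalsec} we work with a sequence of pairs $(g,N)$ in which $N\rightarrow\infty$. Each $g$ is a primitive polynomial of degree $d\geq 1$, with leading coefficient $b>0$ and with a root $\gamma$ which generates the fixed field $K$ of degree $d$. If $d=1$ we assume that both coefficients are positive. We suppose that
$$\max_{1\leq n\leq N}|g(n)|=N^{a+o(1)}$$
for a fixed real $a$. The variable $n$ always runs over $[1,N]$, and $p$ and $l$ denote primes. Implied constants may depend on $K$, $a$ and any other fixed parameters. We write $e(x)=e^{2\pi ix}$ and $e_q(x)=e(x/q)$. In the argument of $e_q$, a fraction with denominator coprime to $q$ is to be interpreted modulo $q$.

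Let $\gamma_1,\ldots,\gamma_d$ be the roots of $g$.

\begin{lem}\label{size}
We have $|g(n)|=N^{a+o(1)}$ uniformly for all but $o(N)$ values of $n$. Moreover $a\geq d$ and
$$b\leq N^{a-d+o(1)},\qquad b|\gamma_i|\leq N^{a-d+1+o(1)}.$$
\end{lem}

\begin{proof}
Put $M=b\prod_i\max(N,|\gamma_i|)$, so that $|g(n)|\leq 2^dM$ for all $n$. With $O(N/\log N)$ exceptions we have $|n-\gamma_i|\geq N/\log N$ for every $i$. This implies that $|n-\gamma_i|\geq\max(N,|\gamma_i|)/(2\log N)$, and so $|g(n)|\geq M(2\log N)^{-d}$. Hence $M=N^{a+o(1)}$, and all the assertions follow.
\end{proof}

We call a prime \emph{bad} if it divides $b\operatorname{disc}(g)$, and \emph{good} otherwise. This integer is nonzero and of size $N^{O(1)}$. There are therefore $O(\log N)$ bad primes, and for fixed $\eta>0$ only $O(1)$ of them exceed $N^\eta$. In particular they contribute $O(\log\log N)$ to $\sum(\log p)/p$.

Let $\rho(m)$ be the number of roots of $g$ modulo $m$. If $p$ is good then $\rho(p^i)=\rho(p)\leq d$ for all $i\geq1$. By Dedekind's theorem the roots $\nu$ modulo $p$ correspond to the first degree prime ideals $\fp$ of $K$ above $p$, through the congruence $b\nu\equiv b\gamma\pmod\fp$. Mertens' estimates for $K$ now show that, for fixed $0<x<y$,
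\begin{equation}\label{mertens}
\sum_{\substack{p\leq N^x\\ p\text{ good}}}\frac{\rho(p)\log p}{p}=(x+o(1))\log N,\qquad
\sum_{\substack{N^x<p\leq N^y\\ p\text{ good}}}\frac{\rho(p)}{p}=\log\frac yx+o(1).
\end{equation}

We measure the smooth part of $g(n)$ by
$$s_\eta(n)=\frac1{\log N}\sum_{p\leq N^\eta}v_p(g(n))\log p,\qquad s(n)=s_1(n).$$

\begin{lem}\label{mean}
For fixed $\eta\in(0,1]$ we have $\sum_ns_\eta(n)\leq(\eta+o(1))N$.
\end{lem}

\begin{proof}
Let $p\leq N$. Since $v_p(g(n))\ll\log N/\log p$, a good prime satisfies
$$\sum_nv_p(g(n))\leq\frac{\rho(p)N}{p-1}+O\left(\frac{\log N}{\log p}\right).$$
The same bound holds for a bad prime with $d$ in place of $\rho(p)$. To see this, extend $v_p$ to $\overline\Q$. As $g$ is primitive, Gauss's lemma gives
$$v_p(g(n))=\sum_i\max(0,v_p(n-\gamma_i)),$$
and for each $i$ and each $j\geq1$ the integers $n$ with $v_p(n-\gamma_i)>j-1$ occupy at most one class modulo $p^j$. We multiply by $\log p$, sum over $p\leq N^\eta$ and use (\ref{mertens}). The bad primes and the error terms contribute $O(N\log\log N)$.
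\end{proof}

Let $J(n)$ be the number of prime factors of $g(n)$ exceeding $N$, counted with multiplicity. For every $n$ we have
\begin{equation}\label{upper}
s(n)\leq a-J(n)+o(1).
\end{equation}
Let $\mathcal B(\varpi)$ be the set of $n$ for which $g(n)$ has a prime factor larger than $N^{1+\varpi}$. If $n\notin\mathcal B(\varpi)$, and $n$ is not one of the exceptions in Lemma \ref{size}, then
\begin{equation}\label{lower}
s(n)\geq a-(1+\varpi)J(n)-o(1).
\end{equation}

\section{Values with a Small Smooth Part}

The next lemma shows that $s(n)$ cannot concentrate at a point below $1$.

\begin{lem}\label{sieve}
For fixed $0\leq x_1\leq x_2<1$ we have
$$\#\{n:x_1\leq s(n)\leq x_2\}\leq\left(2\log\frac{1-x_1}{1-x_2}+o(1)\right)N.$$
\end{lem}

\begin{proof}
Fix a small $\eta>0$. In this proof the constants implied by $O$ do not depend on $\eta$, and $N$ is large in terms of $\eta$. Let $\mathcal R$ be the set of squarefree integers composed of good primes exceeding $N^\eta$, and put
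$$M(x)=\sum_{m\in\mathcal R,\ m\leq N^x}\frac{\rho(m)}m\qquad(0\leq x\leq1).$$
By (\ref{mertens}),
$$M(x)\rightarrow1+\sum_{k\geq1}\frac1{k!}\int_{\substack{t_1,\ldots,t_k>\eta\\t_1+\ldots+t_k\leq x}}\frac{dt_1\ldots dt_k}{t_1\ldots t_k}=1+\int_0^{x/\eta}\omega(u)\,du,$$
where $\omega$ is Buchstab's function, taken to vanish for $u<1$. We have $\omega(u)=\omega_0+O(u^{-2})$ for a constant $\omega_0>0$, see \cite[Chapter III.6]{tenenbaum}. Put $C=\omega_0/\eta$. Since $M$ is monotonic we deduce that
\begin{equation}\label{buchstab}
M(x)=Cx+O(1)
\end{equation}
uniformly for $0\leq x\leq 1$.

We discard those $n$ with $s_\eta(n)>\sqrt\eta$, of which there are $O(\sqrt\eta N)$ by Lemma \ref{mean}. We also discard the $o(N)$ values for which $g(n)$ is divisible by a bad prime exceeding $N^\eta$, or by the square of a good prime in $(N^\eta,N^{1/2}]$. For any remaining $n$ with $x_1\leq s(n)\leq x_2$, the part of $g(n)$ composed of primes in $(N^\eta,N]$ is an integer $m=N^x\in\mathcal R$ with $x_1-\sqrt\eta\leq x\leq x_2$.

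Fix $m$ and one of the $\rho(m)$ possible classes for $n$ modulo $m$. Put $z=(N^{1-\eta}/m)^{1/2}$. For each good prime $p\in(N^\eta,z]$ not dividing $m$, the integer $n$ avoids $\rho(p)$ classes modulo $p$. By the arithmetic large sieve \cite[Theorem 7.14]{ik} the number of such $n$ is at most $(N/m+1+z^2)/G$, where
$$G=\sum_{\substack{k\in\mathcal R,\ k\leq z\\(k,m)=1}}\frac{\rho(k)}k=M\left(\frac{1-\eta-x}2\right)+o(1)=\frac{C(1-x)}2+O(1).$$
We sum over $m$ and the classes, using (\ref{buchstab}) and partial summation. The total, including the discarded values, is at most
$$N\left(\int_{x_1}^{x_2}\frac{2\,dx}{1-x}+O(\sqrt\eta)\right).$$
The lemma follows since $\eta$ is arbitrary.
\end{proof}

The bound is continuous in $x_1$ and $x_2$, so it remains valid if they are altered by $o(1)$. We can now deal with non-integral $a$.

\begin{lem}\label{generic}
Suppose $a=r+\phi$ with $r\in\Z$ and $0<\phi<1$. If $0<\lambda\leq1$ and $\varpi=\lambda\phi(1-\phi)/(3r)$ then, for large $N$,
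$$\#\mathcal B(\varpi)\geq\left(\frac{(1-\lambda)\phi}2+\frac{\lambda\phi^2}6\right)N.$$
\end{lem}

\begin{proof}
Write $\mathcal B=\mathcal B(\varpi)$. By (\ref{upper}) we always have $J(n)\leq r$. Let $\mathcal M$ be the set of $n\notin\mathcal B$ with $J(n)=r$. All but $o(N)$ of these satisfy $\phi-r\varpi-o(1)\leq s(n)\leq\phi+o(1)$, so Lemma \ref{sieve} gives
$$\frac{\#\mathcal M}N\leq2\log\left(1+\frac{r\varpi}{1-\phi}\right)+o(1)\leq\frac{2\lambda\phi}3+o(1).$$
Put $\kappa=1+\phi-(r-1)\varpi$, so that $1<\kappa<2$. By (\ref{lower}), and since $s(n)\geq0$, we have
$$s(n)\geq\kappa-\kappa1_{\mathcal B}(n)-(1+\varpi)1_{\mathcal M}(n)-o(1)$$
for all but $o(N)$ values of $n$. Summing and applying Lemma \ref{mean} we obtain
\begin{align*}
\kappa\frac{\#\mathcal B}N&\geq\phi-r\varpi-\frac{2\lambda\phi}3+\varpi\left(1-\frac{2\lambda\phi}3\right)-o(1)\\
&\geq(1-\lambda)\phi+\frac{\lambda\phi^2}3-o(1).
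\end{align*}
This suffices as $\kappa<2$.
\end{proof}

When $a$ is close to an integer we use the following variant of \cite[Lemma 2]{hb}. Lee argues similarly in \cite[Section 4]{lee}.

\begin{lem}\label{critical}
Let $0<\alpha\leq\delta\leq\frac1{10}$ and suppose that $|a-r|\leq\alpha/10$ for an integer $r\geq2$. If $s(n)\geq1+\delta$ for at least $\alpha N$ values of $n$ then, for large $N$,
$$\#\mathcal B\left(\frac\alpha{10r}\right)\geq\frac{\alpha N}2.$$
\end{lem}

\begin{proof}
Let $\mathcal B$ be the set in question and let $\mathcal S$ be the set of $n$ with $s(n)\geq1+\delta$. By (\ref{upper}) we always have $J(n)\leq r$, and $J(n)\leq r-2$ on $\mathcal S$. On the set $\mathcal M$ where $J(n)=r$ we have $s(n)\leq\alpha/10+o(1)$, so $\#\mathcal M\leq\alpha N/4$ by Lemma \ref{sieve}. For all but $o(N)$ values of $n$,
$$s(n)\geq1-\frac\alpha5+1_{\mathcal S}(n)-1_{\mathcal B}(n)-1_{\mathcal M}(n)-o(1).$$
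Indeed, this follows from $s(n)\geq1_{\mathcal S}(n)$ if $n\in\mathcal B\cup\mathcal M$, and from (\ref{lower}) otherwise. Lemma \ref{mean} now gives $\#\mathcal B\geq(1-\frac15-\frac14-o(1))\alpha N$.
\end{proof}

It remains to find many values with a smooth divisor above $N^{1+\delta}$. We will count them with the next lemma.

\begin{lem}\label{et}
Fix $C\geq1$ and $\delta>0$, and let $N^{1+\delta}\leq M\leq N^{1+2\delta}$. Consider a family of $O(M)$ pairs of integers $(m,\nu)$, repetitions being allowed, with $M<m\leq CM$ and $1\leq\nu\leq m$. Suppose that
$$\sum_{(m,\nu)}e(h\nu/m)\ll MN^{-3\delta}\qquad(1\leq h\leq N^{3\delta}).$$
Then the number of pairs with $\nu\leq N$ is at least
$$\frac NC\sum_{(m,\nu)}\frac1m-O(N^{1-\delta}\log N).$$
\end{lem}

\begin{proof}
Let $R$ be the number of pairs. By the Erd\H os--Tur\'an inequality, the number with $0<\nu/m\leq N/(CM)$ is $RN/(CM)+O(MN^{-3\delta}\log N)$. All of these have $\nu\leq N$, and $R/M\geq\sum1/m$.
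\end{proof}

\section{Large Divisors of Nonlinear Polynomials}

Throughout this section $d\geq2$. We fix $A\geq a$ and put
\begin{equation}\label{params}
k=\lceil3dA\rceil,\qquad\delta=\frac{4^{-k}}{24dk}.
\end{equation}
We will count divisors $pl$ of $g(n)$, where $p$ and $l$ are good primes with
\begin{equation}\label{region}
N^{1/(3d)}<l\leq N^{1/(2d)},\qquad N^{1+\delta}<pl\leq N^{1+2\delta}.
\end{equation}
These conditions imply that $N^{3/4}<p\leq N$.

We need a form of the $q$-analogue of van der Corput's method. The argument is that of \cite[Section 9]{hb} and \cite[Lemmas 3.3 and 3.4]{lee}.

\begin{lem}\label{vdc}
Let $l,l_1,\ldots,l_s$ be distinct primes in $(B^{1/3},B^{2/3}]$. Let $W,W_1,\ldots,W_s$ be functions on $\Z$, bounded by $1$, with periods $l,l_1,\ldots,l_s$ respectively. Suppose that $W(t)=e_l(R(t))$ outside at most $w$ classes modulo $l$. Here $R\in\F_l(T)$ vanishes at infinity and has between $1$ and $w$ poles in $\overline\F_l$, all of them simple. Then, for any interval $I$ of length at most $3B$,
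$$\sum_{t\in I}W(t)W_1(t)\ldots W_s(t)\ll_{s,w}B^{1-2^{-s}/6}.$$
\end{lem}

\begin{proof}
We may assume that $B$ is large. Since $R$ has a simple pole, Weil's bound for rational functions \cite{moreno} shows that the sum of $W$ over a period is $O_w(\sqrt l)$. When $s=0$ our sum is therefore $O_w(Bl^{-1/2}+l)=O_w(B^{5/6})$.

We continue by induction on $s$. Denote the sum by $S$, and put $U=WW_1\ldots W_{s-1}1_I$ and $H=[B^{1/3}]$. We have
$$HS=\sum_tW_s(t)\sum_{i=1}^HU(t+il_s),$$
where only $O(B)$ values of $t$ contribute. Cauchy's inequality gives
$$|S|^2\ll\frac{B^2}H+B\max_{1\leq i<H}\left|\sum_tU(t+il_s)\overline{U(t)}\right|.$$
The shift $il_s$ is nonzero modulo $l$, so its orbits in $\overline\F_l$ have size $l>w$. It therefore cannot preserve the set of poles of $R$. Hence $R(T+il_s)-R(T)$ has between $1$ and $2w$ poles, all simple. The inner sum thus satisfies the hypotheses with $s-1$ and $2w$ in place of $s$ and $w$, and the result follows.
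\end{proof}

The following is our principal estimate.

\begin{lem}\label{nonlinearsum}
Suppose that the box $(P,2P]\times(L,2L]$ is contained in the region (\ref{region}). For $1\leq h\leq N^{3\delta}$ we have
$$\sum_{p,l}\ \sum_{\substack{\nu\bmod pl\\g(\nu)\equiv0\ (pl)}}e\left(\frac{h\nu}{pl}\right)\ll PLN^{-3\delta},$$
where $(p,l)$ runs over the pairs of good primes in the box.
\end{lem}

\begin{proof}
Put $B=(2P)^{1/d}$. Then $N^{3/(4d)}\leq B\leq N^{1/d}$, and so every $l$ lies in $(B^{1/3},B^{2/3}]$.

We begin by parametrising the roots modulo $p$, as in \cite[Lemma 3.1]{lee}. Let $1,\omega_1,\ldots,\omega_{d-1}$ be a basis for the ring of integers $\co$ of $K$. A root modulo $p$ corresponds to a prime ideal $\fp$ of norm $p\leq B^d$. By the pigeonhole principle $\fp$ contains a nonzero element
$$t+u,\qquad u=\sum_{i=1}^{d-1}v_i\omega_i,$$
with integers $|t|,|v_i|\leq B$. We choose one such element for each $\fp$. Writing $F(T)=N_{K/\Q}(T+u)$, we have $F(t)=jp$ with $0<|j|\ll1$. Thus $p$ divides $F(t)$ exactly once. It follows that $u$ generates $K$, and that $t+u$ determines $\fp$. There are $O(B^{d-1})$ possible pairs $(u,j)$.

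Fix such a pair. Let $u_1,\ldots,u_d$ be the conjugates of $u$, ordered in the same way as the $\gamma_i$, and put $D=[\co:\Z[u]]$ and $q=bD$. Then
\begin{equation}\label{index}
D\sqrt{|\operatorname{disc}K|}=\prod_{i<i'}|u_i-u_{i'}|\ll B^{d(d-1)/2}.
\end{equation}
Since $b\gamma\in\co$ we have $q\gamma=G(u)$ for some $G\in\Z[T]$ of degree less than $d$. Lagrange interpolation and (\ref{index}) show that, for $|t|\leq B$,
\begin{equation}\label{Gbound}
G(-t)=\sum_{i}q\gamma_i\prod_{i'\neq i}\frac{-t-u_{i'}}{u_i-u_{i'}}\ll B^{d(d-1)/2}\max_ib|\gamma_i|.
\end{equation}

As $q\leq N^{O(1)}$, only $O(1)$ of our primes $p$ and $l$ divide $q$. Over all $(u,j)$, the terms with $(pl,q)>1$ therefore number $O(B^{d-1}L+P)=O(PLB^{-1/3})$, and we discard them. Let $\mathcal T$ be the set of values of $t$ which remain for our pair $(u,j)$. Let $\mathcal L$ be the set of pairs $\lambda=(l,\nu_l)$, where $l\in(L,2L]$ is good, $l\nmid q$, and $\nu_l$ is a root of $g$ modulo $l$.

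Suppose that $\nu$ corresponds to $t\in\mathcal T$ and $\lambda\in\mathcal L$. We have $q\nu\equiv G(u)\equiv G(-t)\pmod\fp$, so $w=(q\nu-G(-t))/p$ is an integer. Furthermore
$$\frac\nu{pl}=\frac w{ql}+\frac{G(-t)}{qpl},$$
with
$$w\equiv-\frac{G(-t)}p\pmod q,\qquad w\equiv\frac{j(q\nu_l-G(-t))}{F(t)}\pmod l.$$
By the Chinese Remainder Theorem we deduce that
\begin{equation}\label{phase}
e\left(\frac{h\nu}{pl}\right)=\Phi_t(1/l)V_\lambda(t),
\end{equation}
where
$$\Phi_t(x)=e_q\left(-\frac{hG(-t)}px\right)e(y_tx),\qquad y_t=\frac{hG(-t)}{qp},$$
and
$$V_\lambda(t)=e_l(R_\lambda(t)),\qquad R_\lambda(T)=\frac{hj(q\nu_l-G(-T))}{qF(T)}.$$
We define $V_\lambda(t)$ by this formula for all integers $t$, giving it the value $0$ when $l|F(t)$.

We claim that $R_\lambda\in\F_l(T)$ has at least one pole and that its poles are simple. The discriminant of $F$ is $D^2\operatorname{disc}K$, so $F$ is squarefree modulo $l$. Also $l\nmid hj$. If there were no pole then, as $\deg G<\deg F$, the polynomial $G$ would be constant modulo $l$. All the conjugates of $q\gamma$ would then be congruent modulo $l$. Since $d\geq2$ and $l\nmid q$ this would make $l$ bad. The claim follows.

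We next remove the factor $\Phi_t$. We use only that it is an additive character on the rationals with denominator coprime to $q$, together with a bound for $Y=1+\max_{t\in\mathcal T}|y_t|$. By Lemma \ref{size}, (\ref{index}) and (\ref{Gbound}),
$$qY\leq N^{(d-1)/2+o(1)}\left(N^{a-d}+N^{3\delta+a-d+1-3/4}\right)\leq N^{A-1}.$$
For $\boldsymbol\lambda=(\lambda_1,\ldots,\lambda_k)\in\mathcal L^k$ put
$$\sigma(\boldsymbol\lambda)=\sum_{i=1}^k\frac1{l_i}\in(0,1),\qquad V_{\boldsymbol\lambda}(t)=\prod_{i=1}^kV_{\lambda_i}(t).$$
Cover $(0,1)$ by consecutive intervals of length $(YN^{1/2})^{-1}$. Partition $\mathcal L^k$ into classes $\mathcal C$, according to the interval containing $\sigma(\boldsymbol\lambda)$ and the residue of $\sigma(\boldsymbol\lambda)$ modulo $q$. There are $O(N^{A-1/2})$ classes, and they do not depend on $t$. On each class $\Phi_t(\sigma(\boldsymbol\lambda))$ is constant to within $O(N^{-1/2})$. Writing
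$$U(t)=\sum_{\lambda\in\mathcal L}\Phi_t(1/l)V_\lambda(t)$$
and expanding its $k$th power, we therefore obtain
\begin{equation}\label{classes}
\sum_{t\in\mathcal T}|U(t)|^k\leq\sum_{\mathcal C}\sum_{|t|\leq B}\left|\sum_{\boldsymbol\lambda\in\mathcal C}V_{\boldsymbol\lambda}(t)\right|+O(BL^kN^{-1/2}).
\end{equation}

Call a pair $(\boldsymbol\lambda,\boldsymbol\lambda')$ diagonal if none of its $2k$ primes occurs exactly once. There are $O(L^k)$ diagonal pairs in all, and we let $\Delta_{\mathcal C}$ be the number in $\mathcal C\times\mathcal C$. For any other pair we take $l$ to be a prime occurring once, and collect the remaining factors according to their prime. Lemma \ref{vdc} applies with $s\leq2k-1$ and gives
$$\sum_{|t|\leq B}V_{\boldsymbol\lambda}(t)\overline{V_{\boldsymbol\lambda'}(t)}\ll B^{1-\eta},\qquad\eta=\frac{4^{-k}}3.$$
By Cauchy's inequality the class $\mathcal C$ contributes
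$$O\left(B^{1-\eta/2}\#\mathcal C+B\Delta_{\mathcal C}^{1/2}\right)$$
to (\ref{classes}). Our choice of $k$ ensures that $L^k\geq N^A$, so a second use of Cauchy's inequality yields
$$\sum_{\mathcal C}\Delta_{\mathcal C}^{1/2}\ll(N^{A-1/2}L^k)^{1/2}\leq L^kN^{-1/4}.$$
The right side of (\ref{classes}) is thus $O(B^{1-\eta/2}L^k)$. By H\"older's inequality
$$\sum_{t\in\mathcal T}|U(t)|\ll B^{1-\eta/(2k)}L\leq BLN^{-3\delta},$$
since $B\geq N^{3/(4d)}$. We complete the proof by summing over the $O(B^{d-1})$ pairs $(u,j)$.
\end{proof}

\begin{lem}\label{nonlinearcount}
Let $\delta$ be given by (\ref{params}). For large $N$ we have $s(n)\geq1+\delta$ for at least $\delta N/(40dA^2)$ values of $n$.
\end{lem}

\begin{proof}
We apply Lemmas \ref{et} and \ref{nonlinearsum}, with $M=PL$ and $C=4$, to each of the $O(\log^2N)$ boxes in (\ref{region}) for which $P$ and $L$ are powers of $2$. By (\ref{mertens}), the number of triples $(n,p,l)$ satisfying (\ref{region}) and $pl|g(n)$ is at least
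$$\frac N4\left(\int_{1/(3d)}^{1/(2d)}\int_{1+\delta-y}^{1+2\delta-y}\frac{dx\,dy}{xy}+o(1)\right)\geq\left(\frac\delta4\log\frac32+o(1)\right)N.$$
Every $n$ which occurs has $s(n)\geq1+\delta$. For a given $n$ there are at most $4A/3+o(1)$ choices for $p$ and at most $3dA+o(1)$ choices for $l$. The result follows because $\log\frac32>\frac25$.
\end{proof}

\section{Large Divisors of Linear Polynomials}

Now let $g(n)=c+bn$, and assume that $a\geq\frac32$. The function $R_\lambda$ of the last section would vanish identically, so the cancellation has to come from the phase which we removed there. In this section we put
$$k=\lceil2a\rceil,\qquad\delta=\frac1{240k^2},\qquad\mu_1=\frac{a-1}{2k-\frac12},\qquad\mu_2=\frac{a-1}{2k-\frac34}.$$
Then $\frac1{15}\leq\mu_1<\mu_2<\frac14$ and $\log(\mu_2/\mu_1)\geq1/(8k)$. We count divisors $pl_1l_2$ of $g(n)$, where the three primes are good and
\begin{equation}\label{region2}
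N^{\mu_1}<l_1,l_2\leq N^{\mu_2},\qquad N^{1+\delta}<pl_1l_2\leq N^{1+2\delta}.
\end{equation}
Observe that $N^{1/2}<p\leq N$. The next proof combines the method of \cite{karatsuba} with a form of the double large sieve of Bombieri and Iwaniec \cite{bi}.

\begin{lem}\label{linearsum}
Suppose that the box $(P,2P]\times(L_1,2L_1]\times(L_2,2L_2]$ is contained in the region (\ref{region2}). Let $p\in(P,2P]$ be good and let $1\leq h\leq N^{3\delta}$. Then
$$S=\sum_{l_1,l_2}e\left(\frac{h\nu}{pl_1l_2}\right)\ll L_1L_2N^{-3\delta},$$
where $l_i$ runs over the good primes in $(L_i,2L_i]$ and $\nu$ is the root of $g$ modulo $pl_1l_2$.
\end{lem}

\begin{proof}
If $m|c+b\nu$ and $(m,b)=1$ then the quotient is congruent to $c/m$ modulo $b$. Hence $e(h\nu/m)=e_b(hc/m)e(-hc/(bm))$. The summand in $S$ is therefore $\psi(1/(l_1l_2))$, where
$$\psi(x)=e_b\left(\frac{hc}px\right)e(-yx),\qquad y=\frac{hc}{bp}.$$
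Put $Z=b+hc/(pL_1L_2)$. Since $c+bN=N^{a+o(1)}$ we have
$$N^{a-1-2\delta+o(1)}\leq Z\leq N^{a-1+3\delta+o(1)}.$$
On the other hand $L_i^{2k-1}\leq N^{a-1-\mu_2/4}$ and $L_i^{2k}\geq N^{a-1+\mu_1/2}$. As $\delta<\frac1{2000}$ it follows that
\begin{equation}\label{Zbounds}
L_i^{2k-1}=o(Z),\qquad hZ\leq(L_1L_2)^kN^{-1/40}.
\end{equation}

Let $\Sigma_i\subset(0,k/L_i]$ be the set of sums of $k$ reciprocals of good primes from $(L_i,2L_i]$. By the uniqueness of partial fractions such a sum determines its terms up to order. If two distinct elements of $\Sigma_i$ are congruent modulo $b$ then the numerator of their difference is a nonzero multiple of $b$. They therefore differ by at least
\begin{equation}\label{spacing}
b(2L_i)^{-2k}.
\end{equation}

By H\"older's inequality there are numbers $\epsilon(l_2)$ of modulus $1$ for which
$$|S|^k\ll L_2^{k-1}\sum_{l_2}\epsilon(l_2)\left(\sum_{l_1}\psi\left(\frac1{l_1l_2}\right)\right)^k\ll L_2^{k-1}\sum_{\sigma\in\Sigma_1}\left|\sum_{l_2}\epsilon(l_2)\psi\left(\frac\sigma{l_2}\right)\right|.$$
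Since $\#\Sigma_1\ll L_1^k$, a second application gives
\begin{equation}\label{holder}
|S|^{k^2}\ll(L_1L_2)^{k^2-k}\sum_{\sigma\in\Sigma_1}|E(hc\sigma/p,-y\sigma)|,
\end{equation}
where, for $\xi$ modulo $b$ and real $x$,
$$E(\xi,x)=\sum_{\tau\in\Sigma_2}z_\tau e_b(\xi\tau)e(x\tau)$$
with certain coefficients $|z_\tau|\leq k!$.

We use the Sobolev inequality
$$|E(\xi,x_0)|^2\ll\frac1{L_2}\int_{x_0}^{x_0+L_2}\left(|E(\xi,x)|^2+|L_2\partial_xE(\xi,x)|^2\right)dx$$
at each of the points in (\ref{holder}). All the resulting intervals lie in $[-X_0,X_0]$, where $X_0=kL_2Z/b$.

A given pair $(\xi,x)$ arises from at most $h$ values of $\sigma$. Indeed, $\xi$ confines $\sigma$ to at most $(h,b)$ classes modulo $b$, while $x$ confines it to an interval of length
$$\min\left(\frac k{L_1},\frac{L_2}y\right)\ll\frac b{L_1Z}.$$
By (\ref{Zbounds}) this length is less than (\ref{spacing}) for $i=1$, so each class contributes at most one $\sigma$.

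In the same way $1/X_0$ is less than (\ref{spacing}) for $i=2$. Orthogonality in $\xi$, followed by the mean value theorem for well-spaced frequencies \cite{mv}, therefore gives
$$\sum_{\xi\bmod b}\int_{-X_0}^{X_0}|E(\xi,x)|^2\,dx\ll bX_0\sum_\tau|z_\tau|^2\ll ZL_2^{k+1}.$$
The same bound holds for $L_2\partial_xE$, since $L_2\tau\leq k$. We conclude that
$$\sum_{\sigma\in\Sigma_1}|E(hc\sigma/p,-y\sigma)|^2\ll hZL_2^k.$$
Cauchy's inequality, (\ref{holder}) and (\ref{Zbounds}) now show that
$$\left(\frac{|S|}{L_1L_2}\right)^{k^2}\ll\left(\frac{hZ}{(L_1L_2)^k}\right)^{1/2}\leq N^{-1/80}=N^{-3\delta k^2},$$
as required.
\end{proof}

\begin{lem}\label{linearcount}
There is an absolute constant $c_1>0$ such that $c_1a^{-7}\leq\delta$ and, for large $N$, we have $s(n)\geq1+\delta$ for at least $c_1a^{-7}N$ values of $n$.
\end{lem}

\begin{proof}
We sum the bound of Lemma \ref{linearsum} over $p$ and apply Lemma \ref{et}, with $C=8$, to each dyadic box in (\ref{region2}). By (\ref{mertens}) the number of quadruples $(n,p,l_1,l_2)$ satisfying (\ref{region2}) and $pl_1l_2|g(n)$ is at least
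$$\left(\frac\delta8\log^2\frac{\mu_2}{\mu_1}+o(1)\right)N\geq\left(\frac\delta{512k^2}+o(1)\right)N.$$
Each $n$ occurs at most $2a(15a)^2+o(1)$ times, and $k\leq3a$. The lemma follows.
\end{proof}

\section{Proof of the Theorems}\label{finalsec}

Suppose that Theorem \ref{mainthm} fails for some $K$ and $A$. There is then a sequence of counterexamples $(g,N)$ with $N\rightarrow\infty$. These remain counterexamples if we divide $g$ by its content and adjust its sign. After passing to a subsequence we are in the situation of Section \ref{chebsec}, with $d\leq a\leq A$. Let $k$ and $\delta$ be given by (\ref{params}) and put $\alpha=\delta/(40dA^2)$.

If $|a-r|\leq\alpha/10$ for an integer $r$ then $2\leq r\leq2A$, and Lemmas \ref{critical} and \ref{nonlinearcount} give
$$\#\mathcal B\left(\frac\alpha{20A}\right)\geq\frac{\alpha N}2.$$
Otherwise the fractional part $\phi$ of $a$ satisfies $\phi\geq\alpha/10$ and $\phi(1-\phi)\geq\alpha/20$. Lemma \ref{generic} with $\lambda=\frac12$ then gives
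\begin{equation}\label{final}
\#\mathcal B\left(\frac\alpha{120A}\right)\geq\frac{\alpha N}{40}.
\end{equation}
Thus (\ref{final}) holds in both cases. Writing $x=dA\geq4$, we have $k\leq3x+1\leq13x/4$ and $d^2A^3\leq x^3/2$. Hence
$$\frac{120A}\alpha=115200\cdot4^kkd^2A^3\leq748800\,x^42^{6x}\leq2^{13x}.$$
It follows that $\#\mathcal B(\varpi)\geq\varpi N$ for $\varpi=2^{-13dA}$. This contradiction proves Theorem \ref{mainthm}.

For Theorem \ref{linearthm} we pass to a subsequence of counterexamples in the same way, now with $1+\varepsilon\leq a\leq A$. If $a<\frac32$ then Lemma \ref{generic}, with $r=1$ and $\lambda=\frac12$, gives $\#\mathcal B(\varepsilon/12)\geq\varepsilon N/4$. If $a\geq\frac32$ we take $\alpha=c_1A^{-7}$ and use Lemma \ref{linearcount} in place of Lemma \ref{nonlinearcount}, which again leads to (\ref{final}). Either conclusion is a contradiction when $c_0$ is a sufficiently small absolute constant.

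Finally, Theorem \ref{genericthm} is the case $\lambda=1$ of Lemma \ref{generic}, applied to the primitive part of $\pm f(X+n)$, for which $a=d/\theta$.

\end{document}
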